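\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{LEM}{Lemma}
\newtheorem{PRP}[LEM]{Proposition}
\newtheorem{THM}[LEM]{Theorem}
\newtheorem{COR}[LEM]{Corollary}
\theoremstyle{definition}
\newtheorem{COND}[LEM]{Condition}
\newtheorem{REM}[LEM]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SP}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vep}{\varepsilon}

\title{Lattice trees below eight dimensions\\ and the continuum branched polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a uniformly chosen lattice tree in $\Z^d$, $4\le d\le7$, with $n$ vertices and bonds of range $L$. We let $n$ and $L$ tend to infinity with $n$ of order $L^{4d/(8-d)}$, the size at which self-avoidance first has a macroscopic effect. We prove that the rescaled tree, with its metric, measure and embedding, converges to a limit that depends only on $d$ and a coupling constant $g$. For $g=0$ this is the Brownian tree underlying super-Brownian motion. For $g>0$ it is a new object, the analogue for branched polymers of Edwards' polymer measure. Its embedding is not Brownian, and in dimensions $6$ and $7$ its law is singular with respect to the Brownian one. Convergence of random skeletons and of simple random walk follows.

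The limit is identified by a general uniqueness theorem for a pair of equations which describe how a polymer is assembled from smaller ones. No counterterm is computed and the lace expansion is not used.
\end{abstract}

\noindent{\bf Keywords:} Lattice trees, branched polymers, Edwards model, continuum random tree, intersection local time, weak convergence.

\noindent{\bf MSC2020:} 82B41, 60F17, 60J68, 60K35.

\section{Introduction and main results}

Lattice trees are the standard lattice model of branched polymers. Above the upper critical dimension $8$, predicted in \cite{LI}, their self-avoidance disappears in the scaling limit. For sufficiently spread-out bonds and $d>8$, mean-field exponents were established in \cite{HS} (see \cite{DMPS} for a recent alternative approach), and several forms of convergence to super-Brownian motion in \cite{DS,H08,CFHP23}. Cabezas, Fribergh, Holmes and Perkins \cite{CFHP25} proved that the subtree spanned by finitely many random vertices has a Brownian limit, and that such subtrees approximate the whole tree. Their results were used in \cite{BCF} to find the scaling limit of random walk on the tree.

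As noted in \cite{CFHP25}, a Brownian limit is not expected when $d<8$, and one would like to know what replaces it. The physics literature describes this regime by a continuum theory of self-repelling trees \cite{LI,PS}, and Brydges and Imbrie \cite{BI} computed the partition function of an off-lattice model in dimensions $2$ and $3$. For linear polymers the continuum theory is Edwards' model \cite{Ed}, in which Brownian motion is penalized by its self-intersection local time. It was constructed by Varadhan \cite{Va} in the plane, where Stoll \cite{St} obtained it as a limit of walks, and by Westwater \cite{We} and Bolthausen \cite{Bo} in three dimensions, where it is singular with respect to Wiener measure. For trees the same prescription meets no divergence if $d\le3$, and we do not discuss that case. For $4\le d\le 7$ the self-intersection local time of super-Brownian motion is infinite. Rosen \cite{Ro}, following Dynkin \cite{Dy}, renormalized it for $d=4,5$ and found that the renormalization breaks down from $d=6$. To our knowledge no polymer measure for trees has been constructed in any of these four dimensions.

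We construct this measure for every $4\le d\le7$ and every value of the coupling, and prove that it is the scaling limit of strictly self-avoiding spread-out lattice trees. The range of the bonds grows with the size of the tree. We do not obtain a limit for bonds of a fixed range; see Remark~\ref{rem:scope}.

Throughout, $4\le d\le 7$ and
\[\alpha=4-d/2\in[1/2,2].\]
We write $p_u$ for the centred Gaussian density on $\R^d$ with covariance $uI$, and $R_t=\int_0^\infty e^{-tu}p_u\,du$. Constants $c,C,\kappa>0$ may change from line to line.

\subsection{Lattice trees}

Let $D$ be the uniform distribution on $\Z^d\cap[-L,L]^d\setminus\{o\}$, where $o$ is the origin, and let $\sigma^2=\sum_xx_1^2D(x)$, so that $\sigma$ is of order $L$. A lattice tree $T$ is a finite connected acyclic graph with vertices in $\Z^d$, whose bonds $\{x,y\}$ satisfy $D(x-y)>0$. We write $|T|$ for its number of vertices. Let $\T_{n,L}$ be uniform among lattice trees with $n$ vertices that contain $o$, and let $V$ be a uniform vertex of $\T_{n,L}$.

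Without self-avoidance the tree would have spatial extent $\sigma n^{1/4}$. Two macroscopic branches would then share about $n^2/(\sigma n^{1/4})^d=\sigma^{-d}n^{\alpha/2}$ sites. This number plays the role of the coupling constant.

\subsection{Strands and diagrams}

A \emph{strand} $S$ is a compact real tree $(\T,\varrho)$ with a finite Borel measure $\mu$, two distinguished points called the root and the tip, and a continuous map $\phi:\T\to\R^d$ vanishing at the root. The path from root to tip is the \emph{backbone}. We write
\[m(S)=\mu(\T),\qquad \ell(S)=\varrho(\text{root},\text{tip}),\qquad X(S)=\phi(\text{tip}),\qquad\bar\mu=\mu\circ\phi^{-1}.\]
The set $\SP$ of strands, up to isomorphism, carries the spatial Gromov--Hausdorff--Prokhorov topology. Thus $S_n\to S$ if the trees embed isometrically in one compact space so that the sets, measures and distinguished points converge, and $\phi_n(v_n)\to\phi(v)$ whenever $v_n\to v$. This space is Polish \cite{Kh}. A family is relatively compact if the masses are bounded, the $\vep$-covering numbers are bounded for each $\vep$, and the maps $\phi$ are equicontinuous. Let $\SP_+$ be the set of strands for which $\ell>0$ and $\mu$ has full support.

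For $t>0$, the strand $t\cdot S$ is obtained by multiplying $\varrho,\mu,\phi$ by $t,t^2,\sqrt t$ respectively. A lattice tree $T\ni o,x$ defines a strand $[T,x]$ with root $o$ and tip $x$: bonds are unit segments, vertices have unit mass, and $\phi$ is the position divided by $\sigma$, interpolated linearly.

A \emph{diagram} is a finite rooted tree $\ft$. Let $\Sigma_j$ be the set of diagrams whose root is a leaf, which have $j$ further labelled leaves, and whose other nodes have degree three. Then $|\Sigma_{j+1}|\le2^jj!$. Given a strand $S_e$ for each edge of a diagram, we glue the root of each strand to the tip of its parent and translate the embeddings to match. With $\bar\mu_e$ denoting the translated measures, put
\[A^\eta_{ee'}=\iint p_\eta(y-y')\,\bar\mu_e(dy)\,\bar\mu_{e'}(dy'),\qquad A_{ee'}=\lim_{\eta\downarrow0}A^\eta_{ee'},\qquad\A=\sum_{\{e,e'\}:\,e\ne e'}A_{ee'}.\]
The limit is taken in measure, and Lemma~\ref{lem:mom} shows that it exists whenever we need it. So $\A$ measures the intersections between \emph{different} strands.

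\subsection{Continuum polymers}

Write $S_1\circ S_2$ for the strand obtained by gluing $S_2$ to the tip of $S_1$. Write $Y(S_1,S_2,S_3)$ for the strand obtained by gluing both $S_2$ and $S_3$ there. In both cases the root is that of $S_1$ and the tip is that of $S_2$.

\begin{COND}\label{cond}
Let $g\ge0$. A non-zero finite measure $\nu$ on $\SP_+$ is a \emph{$g$-polymer} if it is invariant under $\phi\mapsto-\phi$ and the following hold.
\begin{itemize}
\item[(i)] For all measurable $F\ge0$,
\[\int\!\!\int_0^{\ell(S)}F(S,s)\,ds\,\nu(dS)=\int F\big(S_1\circ S_2,\ell(S_1)\big)\,e^{-gA_{12}}\,d\nu^{\otimes2}.\]
\item[(ii)] For all measurable $F\ge0$,
\[\iint F(S,v)\,\mu(dv)\,\nu(dS)=\int F\big(Y(S_1,S_2,S_3),\text{tip of }S_3\big)\,e^{-g(A_{12}+A_{13}+A_{23})}\,d\nu^{\otimes3}.\]
\item[(iii)] For $\lambda\ge0$ let $\nu_\lambda=e^{-\lambda m}\nu$ and $t=t(\lambda)=1/\nu_\lambda(\SP)$. Under $\nu_\lambda$, $X$ has a density $G_\lambda$, and with constants independent of $\lambda$,
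\[G_\lambda(x)\le C|x|^{2-d}e^{-c\sqrt t|x|},\qquad\|G_\lambda-R_t\|_1\le Ct^{-1-\kappa}.\]
\end{itemize}
\end{COND}

Parts (i) and (ii) are what the formal expression $\exp(-\frac g2\iint\delta(y-y')\,\bar\mu(dy)\bar\mu(dy'))$ would satisfy, but they involve only finite quantities. Part (iii) says that the displacement of a very small polymer is nearly Brownian. If $\nu$ is a $g$-polymer, then $t$ times its image under $S\mapsto t\cdot S$ is a $gt^{-\alpha}$-polymer.

Let $P_0$ be the law of Aldous' continuum random tree of unit mass \cite{A93}, normalized so that $\ell$ has density $\ell e^{-\ell^2/2}$, with a $\mu$-distributed tip and with $\phi$ a standard tree-indexed Brownian motion. Let $\nu^0$ be the law of $\sqrt m\cdot S$, where $S$ has law $P_0$ and $m$ is independent with density $(2\pi m)^{-1/2}e^{-m/2}$. By the classical decompositions of the Brownian tree (\cite{A94} and \cite[Chapter III]{LG}), $\nu^0$ is a $0$-polymer, with $t(\lambda)=\sqrt{1+2\lambda}$ and $G_\lambda=R_t$.

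\subsection{Main results}

\begin{THM}[Convergence]\label{thm:main}
For each $g\ge0$ there is a probability measure $P_g$ on $\SP_+$ such that, if $n,L\to\infty$ with $\sigma^{-d}n^{\alpha/2}\to g$, then
\[n^{-1/2}\cdot[\T_{n,L},V]\ \Longrightarrow\ P_g\qquad\text{in }\SP.\]
For $g=0$ the limit is the Brownian law $P_0$ defined above.
\end{THM}

\begin{THM}[Characterization]\label{thm:char}
For each $g\ge0$ a $g$-polymer $\nu$ exists, and it is unique up to a factor $e^{\lambda m}$, $\lambda\in\R$. Under $\nu$ the mass has a positive continuous density on $(0,\infty)$, and the conditional law of $m^{-1/2}\cdot S$ given $m$ is $P_{gm^{\alpha/2}}$.
\end{THM}

\begin{THM}[The limit is not Brownian]\label{thm:sing}
Let $g>0$ and let $\nu$ be a $g$-polymer.
\begin{itemize}
\item[\emph{(a)}] Under $\nu$, the conditional law of $\phi$ given the pointed measured tree is not that of a tree-indexed Brownian motion, whatever the variance.
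\item[\emph{(b)}] If $d=6$ or $7$, then $\nu$ and $\nu^0$ are mutually singular. Hence $P_g$ and $P_0$ are mutually singular for almost every $g>0$.
\end{itemize}
\end{THM}

The results of \cite{CFHP25,BCF} now have counterparts below eight dimensions.

\begin{COR}[Skeletons and random walk]
In the setting of Theorem~\ref{thm:main} the following hold.
\begin{itemize}
\item[\emph{(a)}] The rescaled subtree spanned by $o$ and $K$ uniform vertices converges to the subtree spanned by the root and $K$ points sampled from $\mu$ under $P_g$.
\item[\emph{(b)}] The largest rescaled distance, intrinsic or Euclidean, between a vertex and its projection on this subtree tends to $0$ in probability as $n\to\infty$ and then $K\to\infty$.
\item[\emph{(c)}] If $W$ is the rate one simple random walk on $\T_{n,L}$ started at $o$, then the annealed law of $(\sigma^{-1}n^{-1/4}W_{2n^{3/2}s})_{s\ge0}$ converges to that of the image under $\phi$ of Brownian motion on $(\T,\varrho,\mu)$ under $P_g$.
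\end{itemize}
\end{COR}
\begin{proof}
Parts (a) and (b) follow from convergence in $\SP$, since the limiting $\mu$ has full support and $\phi$ is continuous. For (c), the graph metric of a tree is its resistance metric, and the normalized degree measure is asymptotic to $\mu$. By \cite[Theorem 7.2]{Cr}, convergence in law of compact, embedded, fully supported measured resistance spaces implies annealed convergence of the embedded processes.
\end{proof}

\begin{REM}\label{rem:scope}
The limit with $L$ fixed corresponds to $g\to\infty$ and remains open. We expect $\nu$ to be absolutely continuous with respect to $\nu^0$ when $d=4,5$, but do not prove this.
\end{REM}

Section~\ref{sec:elem} contains elementary estimates, and Section~\ref{sec:uniq} proves uniqueness. There we first show that at small scales any two polymers agree to all orders in the coupling. We then show that a discrepancy can grow only polynomially from small scales to large ones. Section~\ref{sec:lat} verifies Condition~\ref{cond} for limits of lattice trees of random size, Section~\ref{sec:size} fixes the size, and Section~\ref{sec:sing} proves Theorem~\ref{thm:sing}.

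Some ingredients have well-known antecedents. For $g=0$, equation (ii) is Aldous' recursion \cite{A94}, whose fixed points were studied in \cite{AG}. Expanding to finite order and using repulsion to bound the remainder is the principle of skeleton inequalities \cite{BFF}. We also use tree-graph inequalities \cite{AN,BFG} and a replacement argument in the style of Lindeberg.

\section{Some Elementary Results on Diagrams}\label{sec:elem}

Let
\[\Gamma(x)=|x|^{2-d}\wedge|x|^{-d-3},\qquad\Gamma_t(x)=t^{d/2-1}\Gamma(\sqrt t\,x).\]
The function $\Gamma$ is integrable, has a second moment, and satisfies $\Gamma(x/2)\le C\Gamma(x)$. It lies in $L^{4/3}$ precisely because $d<8$. For $\ft\in\Sigma_{j+1}$, place the root at $0$ and the other leaves at $x,y_1,\dots,y_j$. Let $\Gamma_\ft(x;y)$ be the integral of $\prod_e\Gamma(x_e)$ over the internal nodes, where $x_e$ is the displacement along $e$.

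\begin{LEM}\label{lem:gamma}\,
\begin{itemize}
\item[\emph{(a)}] If $0\le P(x)\le|x|^{-d}\wedge|x|^{-d-3}$ and $\|P\|_1\le1$, then $\Gamma*P\le C\Gamma$. In particular $\Gamma*\Gamma\le C\Gamma$.
\item[\emph{(b)}] If $|H(x)|\le|x|^{2-d}e^{-c|x|}$, then $\Gamma*|H|\le C\|H\|_1^{1/4}\,\Gamma$.
\item[\emph{(c)}] For $\ft\in\Sigma_{j+1}$, $\|\Gamma_\ft(x;\cdot)\|_2\le C^j\Gamma(x)$.
\item[\emph{(d)}] If $s\ge t$ and $F$ is even with $\int F=0$ and $|F|\le\Gamma_s$, then
\[\big|F+2(s-t)R_t*F+(s-t)^2R_t*R_t*F\big|\le C\Gamma_t.\]
\end{itemize}
\end{LEM}
\begin{proof}
(a),(b) In $\int\Gamma(y)P(x-y)\,dy$ the region $|y|\ge|x|/2$ contributes at most $C\Gamma(x)\|P\|_1$, and similarly for $H$. On the remaining region $|x-y|\ge|x|/2$. For (a) use $\int_{|y|<|x|/2}\Gamma\le C(|x|^2\wedge1)$. For (b), H\"older's inequality bounds the contribution of this region by
\[\Big(\int_{|y|<|x|/2}\Gamma(y)^{4/3}|H(x-y)|\,dy\Big)^{3/4}\|H\|_1^{1/4}\le C\Gamma(x)\|H\|_1^{1/4}.\]

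(c) We have $\Gamma(x)\Gamma(y)\le C\Gamma(x+y)(\Gamma(x)+\Gamma(y))$. Deleting the leaf $y_j$ leaves a diagram with one edge $(a,b)$ to which it was attached, and
\[\int\Gamma(a-u)\Gamma(u-b)\Gamma(u-y_j)\,du\le C\Gamma(a-b)\big[\Gamma*\Gamma(a-y_j)+\Gamma*\Gamma(b-y_j)\big].\]
By Young's inequality $\Gamma*\Gamma\in L^2$. So the bracket has bounded $L^2(dy_j)$ norm, and (c) follows by Minkowski's inequality and induction.

(d) By scaling take $t=1$. Then $\Gamma_s\le\Gamma$ and $R_1\le C\Gamma$, and (a) applies to a multiple of $s\Gamma_s$. This handles the first two terms. The function $W=R_1*R_1=\int ue^{-u}p_u\,du$ satisfies $W+|\nabla^2W|\le C\Gamma$, and
\[W*F(x)=\tfrac12\int F(y)\big[W(x+y)+W(x-y)-2W(x)\big]dy.\]
For $|y|>1$ we have $s^2\Gamma_s(y)\le\Gamma(y)$, so this region contributes at most $C\Gamma(x)$ to $s^2|W*F|$. By Taylor's formula the rest is at most $C\int_{-1}^1\int P(y)\Gamma(x+\theta y)\,dy\,d\theta$, where $P(y)=s^2|y|^2\Gamma_s(y)1_{\{|y|\le1\}}$. This function has bounded integral, is at most $|y|^{-d}$, and is supported in the unit ball. These properties are preserved by the push-forward under $y\mapsto\theta y$, so (a) applies.
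\end{proof}

Call a non-zero finite measure $\nu$ on $\SP_+$ \emph{admissible} if it satisfies Condition~\ref{cond}(iii), and the left side of (ii) is at most the right side with the exponential removed. Write $\nu(dS|x)\,dx$ for its disintegration along $X$. Its \emph{$j$-point function} is the density in $y\in(\R^d)^j$ of $\int\bar\mu^{\otimes j}(dy)\,\nu(dS|x)$.

Let $G^j_\lambda(x;y)$ be the $j$-point function of $\nu_\lambda$. For $t=t(\lambda)$ let $\nu^{(t)}$ be the probability measure given by $t$ times the image of $\nu_\lambda$ under $S\mapsto t\cdot S$, and let $H^j_t$ be its $j$-point function. Set
\[\|F\|_*=\operatorname*{ess\,sup}_x\|F(x;\cdot)\|_2/\Gamma(x).\]

\begin{LEM}\label{lem:mom}\,
\begin{itemize}
\item[\emph{(a)}] If $\nu$ is admissible, its $j$-point functions exist and
\[\|H^j_t\|_*\le C^{j+1}j!,\qquad\int\|G^j_\lambda(x;\cdot)\|_2\,dx\le C^{j+1}j!\,t^{-1-j\alpha/2}.\]
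\item[\emph{(b)}] Give the edges of a diagram independent strands with admissible distributions $\nu_e$. Then $A^\eta_{ee'}$ converges in every $L^p$, $p<\infty$. For pairs of distinct edges $\{e_i,e_i'\}$, $i\le r$, and bounded functions $\Psi_e$,
\begin{equation}\label{eq:mom}
\int\prod_{i=1}^rA_{e_ie_i'}\prod_e\Psi_e(S_e)\,\nu_e(dS_e|x_e)=\int\prod_eG_e\big(x_e;(y_i-a_e)_{i\in I_e}\big)\,dy_1\cdots dy_r.
\end{equation}
Here $I_e=\{i:e\in\{e_i,e_i'\}\}$, $a_e$ is the position of the root of $S_e$, and $G_e$ is the $|I_e|$-point function of $\Psi_e\nu_e$. The right side is at most $\prod_e\|G_e(x_e;\cdot)\|_2$ in absolute value.
\end{itemize}
\end{LEM}
\begin{proof}
(a) Iterating the inequality in the definition of admissibility, and using $H^0_t\le C\Gamma$, gives $H^j_t\le C^{2j+1}\sum_{\ft\in\Sigma_{j+1}}\Gamma_\ft$. Apply Lemma~\ref{lem:gamma}(c). The second bound follows by scaling.

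(b) We use the generalized Cauchy--Schwarz inequality \cite{Fi}: if each variable occurs in exactly two of the functions $F_e$, then $\int\prod|F_e|\le\prod\|F_e\|_2$. For a product of factors $A^{\eta_i}_{e_ie_i'}$, \eqref{eq:mom} holds with one of the two occurrences of $y_i$ smoothed by $p_{\eta_i}$. Smoothing is a contraction on $L^2$ and converges strongly to the identity. So all these moments are bounded and converge as the $\eta_i$ tend to $0$. The case $r=2$ shows that $A^\eta_{ee'}$ is Cauchy in $L^2$, and the higher moments give the rest.
\end{proof}

Since $A^\eta$ is bilinear, $A$ is additive when a strand is decomposed. So for a $g$-polymer, (i) and (ii) may be applied to any one strand of a diagram carrying the weight $e^{-g\A}$, and the result is a larger diagram with its own weight $e^{-g\A}$. In particular, sampling $j$ points from $\mu$ gives
\begin{equation}\label{eq:sample}
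\nu(dS)\,\mu^{\otimes j}(dv)=\sum_{\ft\in\Sigma_{j+1}}\text{image under gluing of }\ e^{-g\A}\prod_{e\in\ft}\nu(dS_e).
\end{equation}

A \emph{monomial} is a function $\Psi(S)=e^{-qm}\int f\,d\mu^{\otimes j}$, with integers $q\ge1$ and $j\ge0$. Here $f\ge0$ is a bounded Lipschitz function of the mutual distances and the $\phi$-values of the root, the tip and the $j$ integration variables. Monomials are bounded, continuous and closed under products. They separate the points of $\SP_+$ by the reconstruction theorem for marked metric measure spaces \cite{DGP}. Hence they determine finite measures on $\SP_+$, and their products do the same on $\SP_+^k$. Attaching a subtree of mass $\vep$, without moving root or tip, changes a monomial by $O(\vep)$.

\section{A General Uniqueness Theorem}\label{sec:uniq}

\begin{THM}\label{thm:uniq}
If $\nu$ and $\nu'$ are $g$-polymers, then $\nu'=e^{\lambda m}\nu$ for some $\lambda\in\R$.
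\end{THM}

Primes will refer to $\nu'$. The function $t(\lambda)$ increases to infinity, and we write $\lambda(t)$ for its inverse.

\subsection{Agreement to all orders at small scales}

\begin{PRP}\label{prop:orders}
Let $\Delta_j(t)=\|H^j_t-H'^j_t\|_*$. For all $j$ and $a$, $\Delta_j(t)=O(t^{-a})$ as $t\to\infty$. Moreover $\lambda(t)\sim t^2/2$, and there is a $\lambda_*$ such that $\lambda(t)-\lambda'(t)=\lambda_*+O(t^{-a})$ for all $a$.
\end{PRP}
\begin{proof}
The first claim holds for $a=0$ by Lemma~\ref{lem:mom}(a). Assume it for some $a$ and all $j$. We prove it for $a+\kappa'$, where $\kappa'=\alpha\wedge(\kappa/4)$ and $\kappa$ is a valid exponent in Condition~\ref{cond}(iii) for both measures.

The measure $\nu^{(t)}$ has coupling $g_t=gt^{-\alpha}$. For a diagram $\ft$ write
\[\int e^{-g_t\A}\prod_e\nu^{(t)}(dS_e|x_e)=\prod_eH^0_t(x_e)+Q_\ft(x).\]
Expand the exponential to order $M-1$, with remainder at most $(g_t\A)^M$. By \eqref{eq:mom} each term is a bounded multilinear form in the functions $H^j_t$. Taking $M\alpha\ge a+\alpha$ we obtain
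\begin{equation}\label{eq:Q}
|Q_\ft|\le Ct^{-\alpha}\prod_e\Gamma(x_e),\qquad|Q_\ft-Q'_\ft|\le Ct^{-a-\alpha}\prod_e\Gamma(x_e).
\end{equation}
Together with \eqref{eq:sample} and Lemma~\ref{lem:gamma}(c), this gives $\Delta_j\le C(\Delta_0+t^{-a-\alpha})$. It remains to improve $\Delta_0$.

Write $H=H^0_t$, $U(x)=\int H^1_t(x;y)\,dy$ and $v=\int U$. By (ii), $U=H*H+r$, where $r$ is an integral of $Q_\ft$ for $\ft\in\Sigma_2$. Then $E=U/v-H*H=(r-(v-1)H*H)/v$ is even and has integral zero. For large $t$, \eqref{eq:Q} gives
\begin{equation}\label{eq:E}
|v-1|\le Ct^{-\alpha},\qquad|v-v'|\le Ct^{-a-\alpha},\qquad|E-E'|\le Ct^{-a-\alpha}\Gamma.
\end{equation}
Differentiating $\nu_\lambda$ in $\lambda$ inserts a factor $-m$. Hence $d\lambda/dt=t/v$, and $G_{(t)}:=G_{\lambda(t)}$ satisfies
\[-\partial_tG_{(t)}=G_{(t)}*G_{(t)}+t^{d/2-2}E(\sqrt t\,\cdot).\]
So the difference $B_t=G_{(t)}-G'_{(t)}$ solves $-\partial_tB_t=2R_t*B_t+F_t$, where
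\[F_t=t^{d/2-2}\big[(H-H')*(H+H'-2R_1)+E-E'\big](\sqrt t\,\cdot).\]
This function is even and has integral zero. Condition~\ref{cond}(iii), Lemma~\ref{lem:gamma}(b) and \eqref{eq:E} show that $|F_t|\le Ct^{-1-a-\kappa'}\Gamma_t$.

We solve the equation by Fourier transform. Since $\hat R_t(\xi)=(t+|\xi|^2/2)^{-1}$, it reads $\partial_t(\hat B_t/\hat R_t^2)=-\hat F_t/\hat R_t^2$. As $B_s$ is even with integral zero, (iii) gives $|\hat B_s(\xi)|\le|\xi|^2\int|x|^2|B_s|=o(s^{-2})$ for fixed $\xi$. There is therefore no boundary term at infinity, and
\[\hat B_t=\int_t^\infty\big(1+(s-t)\hat R_t\big)^2\hat F_s\,ds.\]
By Lemma~\ref{lem:gamma}(d), $|B_t|\le Ct^{-a-\kappa'}\Gamma_t$, which is the required bound on $\Delta_0$. This completes the induction. The statements about $\lambda(t)$ follow from $d\lambda/dt=t/v$ and \eqref{eq:E}.
\end{proof}

\subsection{From small scales to all scales}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
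Put $\theta_\lambda=\nu_\lambda$ and $\theta'_\lambda=\nu'_{\lambda-\lambda_*}$. Choose $\lambda_0$ so that for $\lambda\ge\lambda_0$ both are defined and have mass at most $\lambda^{-1/2}$. Let $D_j(\lambda)$ be the $L^1(dx;L^2(dy))$ norm of the difference of their $j$-point functions. For $u,u'\ge1$ we have $|\nu'_u-\nu'_{u'}|\le|u-u'|\nu'$. So Proposition~\ref{prop:orders} gives
\begin{equation}\label{eq:Dj}
D_j(\lambda)=O(\lambda^{-a})\quad\text{for all }j,a.
\end{equation}

Define
\[M_k(\lambda)=\sup\Big|\int f\,e^{-g\A}\,(\theta_\lambda-\theta'_\lambda)(dS_0)\prod_{i=1}^k\pi_i(dS_i)\Big|.\]
The supremum is over all diagrams with edges labelled $0,\dots,k$ in any order, all measurable functions $|f|\le1$ of the displacements $X(S_i)$, and all $\pi_i$ that are normalized versions of $\theta_u$ or $\theta'_u$ for some $u\ge\lambda_0$. The function $M(\lambda)=\sup_k2^{-k}M_k(\lambda)$ is bounded and continuous.

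For $\Lambda>\lambda$ we have $\theta_\lambda=\theta_\Lambda+\int_\lambda^\Lambda m\,\theta_u\,du$. By (ii), the factor $m$ replaces $S_0$ by three strands. Write $\theta_u^{\otimes3}-\theta_u'^{\otimes3}$ as a telescoping sum of three terms. Each has one factor $\theta_u-\theta'_u$ and two factors of mass at most $u^{-1/2}$. Hence
\[M_k(\lambda)\le M_k(\Lambda)+3\int_\lambda^\Lambda M_{k+2}(u)\,\frac{du}u,\]
and by Gronwall's inequality
\begin{equation}\label{eq:gron}
M(\lambda)\le(\Lambda/\lambda)^{12}M(\Lambda).
\end{equation}

To bound $M(\Lambda)$, write $\A=\A_0+\A_1$ with $\A_0=\sum_iA_{0i}$. The factor $fe^{-g\A_1}$ is bounded by one, and depends on $S_0$ only through $X(S_0)$. Expand $e^{-g\A_0}$ to order $J-1$. The term of order $r$ is a sum of $k^r$ products $A_{0i_1}\cdots A_{0i_r}$. In such a product replace $A$ by $A^\eta$, and integrate first over $S_0$ with $X(S_0)$ fixed. This produces the difference of the two $r$-point functions. Now take absolute values, discard $fe^{-g\A_1}$, and integrate over the other strands as in Lemma~\ref{lem:mom}(b). By Lemma~\ref{lem:mom}(a) the result is at most $C_rD_r(\Lambda)$, uniformly in $\eta$, the diagram and the $\pi_i$. The remainder is bounded in the same way, with $\theta_\Lambda+\theta'_\Lambda$ in place of the difference. Thus
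\[M_k(\Lambda)\le C_J(1+k)^J\Big(\sum_{r<J}D_r(\Lambda)+\Lambda^{-J\alpha/4}\Big).\]
Since $J$ is arbitrary, \eqref{eq:Dj} shows that $M(\Lambda)=o(\Lambda^{-12})$. By \eqref{eq:gron}, $M(\lambda)=0$ for every $\lambda\ge\lambda_0$.

Replacing one strand at a time, we conclude that $\int fe^{-g\A}\prod_e\theta_\lambda(dS_e)$ is unchanged when $\theta_\lambda$ is replaced by $\theta'_\lambda$, for every diagram. By (i), inserting a factor $\prod_e\ell(S_e)^{n_e}$ yields a finite sum of such integrals over subdivided diagrams. Also $\int\ell^n\,d\theta_\lambda\le n!\,\theta_\lambda(\SP)^{n+1}$ by (i), so these moments determine the distribution. Hence the joint distribution of $(\ell(S_e),X(S_e))_e$ is the same for the two models. By \eqref{eq:sample}, $\theta_{\lambda_0}$ and $\theta'_{\lambda_0}$ give the same integral to every monomial, so they are equal.
\end{proof}

\section{Verification of Condition~\ref{cond} for Lattice Trees}\label{sec:lat}

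\subsection{Estimates on the two-point function}

For $z>0$ give a lattice tree the weight $w(T)=z^{|T|}\prod_{\{x,y\}\in T}D(x-y)$. A \emph{lattice strand} is a lattice tree with a root $u$ and a tip. Its \emph{length} is the number of vertices on its backbone. It is \emph{planted at} $v$ if we sum over $u$ with the extra factor $D(u-v)$. Let $\tau_k(x)$ be the total weight of strands of length $k\ge1$ planted at $o$ with tip $x$, and let $\tau_0=1_{\{o\}}$. Put
\[b_k=\sum_x\tau_k(x),\qquad\bar\tau=\sum_{k\ge0}\tau_k,\qquad N=N(z)=\sum_{k\ge0}b_k,\qquad\gamma=\sigma^{-d}N^\alpha.\]
The function $N(z)$ increases continuously from $1$ to $\infty$ on its interval of convergence \cite{BFG}. We always assume $N<\infty$.

Cutting a backbone bond gives $\tau_{k+l}\le\tau_k*\tau_l$. The difference is the weight of the pairs of strands that share a vertex. To estimate it, let
\[\Theta=\sum_{i\ge0,\,j\ge1}(1+N/j)^{1/4}\|\tau_i*\tau_j*\bar\tau*\bar\tau\|_\infty,\qquad\vep_l=\Theta\,(1\wedge l/N)^{1/4},\qquad B=\sup_{k\ge0}b_k.\]
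Take a strand of length $k$, and one of length $l$ planted at a given displacement from the tip or planting point of the first. If they share a vertex, cut each strand where the path to that vertex leaves its backbone. Four of the resulting pieces form a loop, and the other two are summed freely. This shows that
\begin{equation}\label{eq:hit}
\text{the weight of intersecting pairs is at most }B^2\vep_l.
\end{equation}
The same decomposition gives the bound $BN\vep_l$ for the sum over $k$, the bound $BN\Theta$ for the sum over $l$, and $N^2\Theta$ for the sum over both.

\begin{PRP}\label{prop:lat}
There is a $\gamma_0>0$ such that the following hold whenever $\gamma\le\gamma_0$, with constants depending only on $d$.
\begin{itemize}
\item[\emph{(a)}] $\Theta\le C\gamma$, \ $1-2k/N\le b_k\le2\wedge Ce^{-ck/N}$, \ and \ $|b_k-(1-1/N)^k|\le C\gamma$.
\item[\emph{(b)}] For $k\ge1$, \ $\tau_k(x)\le C(\sigma^2k)^{-d/2}\exp\big(-ck/N-c|x|^2/(\sigma^2k)\big)$.
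\item[\emph{(c)}] $\|\tau_k/b_k-D^{*k}\|_1\le C\vep_k^\kappa$ for $k\le N/8$, \ and \ $\sum_k\|\tau_k-(1-1/N)^kD^{*k}\|_1\le CN\gamma^\kappa$.
\item[\emph{(d)}] $z\frac{dN}{dz}=(1+O(\sqrt\gamma+1/N))N^3$ and $z\frac{dN}{dz}\le N^3$. Also $N(ze^{-u})\le Cu^{-1/2}$ for $0<u\le1$.
\end{itemize}
\end{PRP}
\begin{proof}
We assume that $\Theta\le\theta_0$, a small constant, and deduce that $\Theta\le C_1\gamma$. Both $\Theta$ and $\gamma$ are continuous and increasing in $z$, and $\Theta=0$ at $z=0$. So the assumption is justified once $\gamma_0\le\theta_0/(2C_1)$. Since $\gamma\le\gamma_0$ forces $L$ to be large, we may use the standard bounds \cite{vHS}
\[|\hat D(\xi)|\le e^{-cq},\quad q=1\wedge\sigma^2|\xi|^2,\quad\xi\in[-\pi,\pi]^d,\qquad\|D^{*k}\|_2\le C(\sigma^2k)^{-d/4}.\]

\emph{Total weights.} If $B=b_k>1$, then \eqref{eq:hit} gives $B\ge b_{2k}\ge B^2(1-\Theta)$. Hence $B\le1+2\Theta$. Submultiplicativity gives $N\le2k+b_kN$. Some $k\le3N$ has $b_k\le1/2$, so $b_k\le Ce^{-ck/N}$ for all $k$. The tail sums $r_k=\sum_{l\ge k}b_l$ satisfy $r_k=Nb_k+O(N\Theta)$. Hence $r_{k+1}=(1-1/N)r_k+O(\Theta)$, and $b_k=(1-1/N)^k+O(\Theta)$.

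\emph{Short strands.} Let $f_k=\tau_k/b_k$, so that $f_1=D$, and let $k_*=1\vee\lfloor N/8\rfloor$. For $2\le k\le k_*$ put $k'=\lfloor k/2\rfloor$ and $k''=\lceil k/2\rceil$. Then
\begin{equation}\label{eq:halve}
f_k=\frac{f_{k'}*f_{k''}-e}{1-\|e\|_1},\qquad0\le e\le f_{k'}*f_{k''},\qquad\|e\|_1\le8\vep_k.
\end{equation}
Along successive halvings of $k$, the numbers $\sqrt{\vep_\cdot}$ sum to at most $C\sqrt{\vep_k}$. Let $u_k=\log\sum_xf_k(x)\cosh(hx_1)$. Testing \eqref{eq:halve} against $\cosh(hx_1)-1$ gives $u_k\le(u_{k'}+u_{k''})/(1-8\vep_k)$. Therefore
\begin{equation}\label{eq:subg}
u_k\le2ku_1\le Ck\sigma^2h^2\qquad(h\in\R,\ k\le k_*).
\end{equation}
Next test \eqref{eq:halve} against $1-\cos(\xi\cdot x)$. By Cauchy--Schwarz and the fourth moment bound from \eqref{eq:subg},
\[|\hat f_k-\hat f_{k'}\hat f_{k''}|\le C\sqrt{\vep_k}\,(1\wedge kq).\]
So $d_k=|\hat f_k-\hat D^k|$ satisfies $d_k\le d_{k'}+d_{k''}+C\sqrt{\vep_k}\,kq$, whence $d_k\le C\sqrt{\vep_k}\,kq$. When $kq$ exceeds a large constant we have $|\hat D|^{k'}\le1/8$, and instead
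\[d_k\le d_{k'}(d_{k''}+1/8)+d_{k''}/8+C\sqrt{\vep_k}.\]
For small $\theta_0$, induction now gives $d_k\le C\sqrt{\vep_k}$ for all $\xi$ and $k\le k_*$. By Parseval's identity,
\[\|f_k\|_2\le2\|\hat f_{k'}\hat f_{k''}\|_2\le C\sqrt{\theta_0}\,\|f_{k'}\|_2+2\|D^{*k''}\|_2,\]
and another induction gives $\|f_k\|_2\le C(\sigma^2k)^{-d/4}$. It follows that $\|f_{k'}*f_{k''}-D^{*k}\|_2\le C\sqrt{\vep_k}(\sigma^2k)^{-d/4}$. Both distributions have second moment $O(\sigma^2k)$, so their $\ell^1$ distance is at most $C\inf_{R\ge1}(\sqrt{\vep_k}R^{d/2}+R^{-2})$. With \eqref{eq:halve} this proves the first part of (c).

\emph{All lengths.} For $k\ge2$ and $j=k'\wedge k_*$ we have $\tau_k\le\tau_j*\tau_j*\tau_{k-2j}$. Hence $\|\tau_k\|_\infty\le C(\sigma^2k)^{-d/2}e^{-ck/N}$, a bound which is clear for $k=1$. Cutting into pieces of length at most $k_*$ and using \eqref{eq:subg} gives $\sum_x\tau_k(x)e^{hx_1}\le Ce^{C\Theta k/N+Ck\sigma^2h^2}$. In $\tau_k\le\tau_{k'}*\tau_{k''}$, one factor has displacement at least $|x|/2$. Apply the resulting tail bound to that factor and the supremum bound to the other. This proves (b), for small $\theta_0$. Consequently
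\[\Theta\le C\sigma^{-d}\sum_{n\ge1}n^{3-d/2}(1+N/n)^{1/4}e^{-cn/N}\le C_1\gamma,\]
where we used $d\le7$. This closes the argument and proves (a).

Cutting into pieces of length at most $k_*$ also gives $\|\tau_k-(1-1/N)^kD^{*k}\|_1\le C^{1+k/N}\gamma^\kappa$. This norm is at most $Ce^{-ck/N}$ as well. A suitable geometric mean of the two bounds gives the second part of (c).

(d) The derivative $z\,dN/dz$ counts strands with one more marked vertex. That vertex lies on the backbone or is the tip of a strand planted on it, so
\begin{equation}\label{eq:size}
\text{strands of length $k$ contribute at most }kb_kN.
\end{equation}
Moreover $\sum_kkb_k\le N^2$, and by (a) this sum is $(1+O(\sqrt\gamma+1/N))N^2$. By the sentence after \eqref{eq:hit}, the configurations in which the new strand meets the old one have weight at most $2N^3\Theta$. This gives the first two claims. Integrating the derivative of $N^{-2}$ gives the third.
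\end{proof}

For the rest of this section we fix a sequence of pairs $(L,z)$ with $N\to\infty$ and $\gamma\to g\in[0,\gamma_0/2]$. We study the measures
\[\nu_L=N^{-1}\sum_x\sum_{T\ni o,x}w(T)\,\delta_{N^{-1}\cdot[T,x]},\]
which have mass $1-1/N$ and are invariant under exchange of root and tip. Cutting a tree at the branch points of the subtree spanned by given vertices yields the tree-graph inequality
\begin{equation}\label{eq:tg}
\sum_{T\ni o,x,y_1,\dots,y_j}w(T)\le2\sum_{\ft\in\Sigma_{j+1}}\ \sum_{\text{internal nodes}}\ \prod_e\bar\tau(x_e).
\end{equation}
The same bound holds for trees planted at $o$. So all moments of $m$ under $\nu_L$ are bounded, as are those of $\ell$.

\subsection{Tightness}

\begin{PRP}\label{prop:tight}
For each $\vep>0$ there is an $\eta>0$ such that, for all large $L$, the following hold outside a set of $\nu_L$-measure $\vep$.
\begin{itemize}
\item[\emph{(a)}] The mass and the $\vep$-covering number are at most $1/\eta$.
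\item[\emph{(b)}] $|\phi(v)-\phi(v')|\le\vep$ whenever $\varrho(v,v')\le\eta$.
\item[\emph{(c)}] Every ball of radius $\vep$ that misses the root has mass at least $\eta$.
\end{itemize}
Consequently $(\nu_L)$ is tight, and every limit point is a probability measure on $\SP_+$.
\end{PRP}
\begin{proof}
We may restrict to $m\le R$ for a large $R$. Give the vertices independent uniform labels in $[0,1]$. Let $\mathcal M_u$ consist of $o$ and the vertices with label at most $u$.

Fix $u\le1/2$ and a large constant $K$, and put $k=\lceil Ku^{-1/2}\rceil$. Call a strand of length $k$ \emph{bare} if no label at most $u$ occurs within graph distance $Kk$ of its backbone. The strands with no such label at all have weight $b_k(z(1-u))\le Ce^{-cK}$, by Proposition~\ref{prop:lat}(a),(d). In any other bare strand, the smallest label $u'$ sits at the tip of a side strand longer than $Kk$. These strands therefore have weight at most
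\[Ck\int_0^u\sum_{l>Kk}b_l(z(1-u'))\,du'\le Ck\int_0^\infty u'^{-1/2}e^{-cKk\sqrt{u'}}\,du'\le C/K.\]
Choose $K$ so that bare strands have total weight at most $1/2$.

Put $s=uN^2$ and $j=\lceil s^{1/4}\rceil$. Suppose that $y\in\mathcal M_{2u}$ is at graph distance more than $(j+K)k$ from $\mathcal M_u$. Then the strand from $o$ to $y$ ends in $j$ consecutive bare strands. The choice of the original tip gives a factor at most $RN^2$. So the expected number of such $y$ is at most
\[N^{-1}\cdot RN^2\cdot N\cdot2u\cdot2^{-j}=2Rs\,2^{-j}.\]
Note that $(j+K)k\le CNs^{-1/4}$ for $s\ge1$.

Next fix a constant $C'$, and consider pairs in $\mathcal M_{2u}$ with $\varrho\le C's^{-1/4}$ whose $\phi$-values differ by more than $s^{-1/16}$. Regard the tree as a strand joining the pair. By Proposition~\ref{prop:lat}(b), the expected number of such pairs is at most $CR^2s^2\exp(-cs^{1/8})$.

Sum both bounds over those $u\in\{1/2,1/4,\dots\}$ for which $s\ge s_0$. The sums tend to $0$ as $s_0\to\infty$. Since $\mathcal M_1$ contains every vertex, chaining shows that outside a small set the following hold for all these $u$. Every point is within $\varrho$-distance $Cs^{-1/4}$ of $\mathcal M_u$, and points with $\varrho\le s^{-1/4}$ have $\phi$-values within $Cs^{-1/16}$. This proves (b), and also (a), because $\mathcal M_u$ has expected size at most $1+Rs$.

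For (c), fix $s$ with $Cs^{-1/4}<\vep$. If a ball violating (c) exists, choose one without looking at the labels. It meets $\mathcal M_u$ with conditional probability at most $s\eta$, whereas the net property forces it to do so. This proves (c). Finally $\nu_L(\ell\le\eta)\le2\eta+o(1)$, since $b_k\le2$.
\end{proof}

\subsection{From self-avoidance to intersection local time}

Pass to a subsequence along which $\nu_L\to\nu$. The measure $e^{-\lambda m}\nu_L$ corresponds to replacing $z$ by $ze^{-\lambda/N^2}$, for which the value of $\gamma$ tends to $gt(\lambda)^{-\alpha}$. So Proposition~\ref{prop:lat}(b),(c) and the central limit theorem give Condition~\ref{cond}(iii).

Consider a tree $T\ni o,x$ with a further vertex $y$. Discard the cases in which $y$ is on the backbone or its path leaves the backbone at $x$. These have weight $O(N^2)$, against a normalization $N^3$. The other configurations correspond bijectively, with equal weights, to triples of \emph{vertex-disjoint} strands, the last two planted at the tip of the first. Dropping the disjointness and letting $L\to\infty$ shows that $\nu$ is admissible. It remains to find the effect of the disjointness.

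Translate the junction to $o$. Since $\nu_L$ is invariant under exchange of root and tip, each of the three vertex sets is then that of a $\nu_L$-strand rooted or planted at $o$. For such a strand and a monomial $\Psi$, define on $(\R^d)^j$
\[h^j_L(y)=(\sigma\sqrt N)^{dj}N^{-2j}\int\Psi\;1\big\{\lfloor\sigma\sqrt Ny_i\rfloor,\ i\le j,\text{ are distinct vertices other than }o\big\}\,d\nu_L.\]

\begin{LEM}\label{lem:L2}
The functions $h^j_L$ are dominated by a fixed function in $L^1\cap L^2$. They converge in $L^2$ to the density $h^j$ of $\int\Psi\,\bar\mu^{\otimes j}\,d\nu$.
\end{LEM}
\begin{proof}
Weak convergence is clear. By Proposition~\ref{prop:lat}(b), for each fixed $R$,
\[\sum_{k\ge1}\tau_k(x)\le C_RN(\sigma\sqrt N)^{-d}\,\Gamma(\xi)\qquad\text{whenever }\big|\xi-x/(\sigma\sqrt N)\big|\le R/\sqrt N.\]
In \eqref{eq:tg} some edges carry $\tau_0$, but no path of such edges joins two of the distinct points $o,y_1,\dots,y_j$. Each such edge can be reinserted as a short edge carrying $\Gamma$, because $1\le CN\int_{|\xi|\le1/\sqrt N}\Gamma(\xi)\,d\xi$. It follows that $h^j_L\le C_j\sum_\ft\int\Gamma_\ft(x;\cdot)\,dx$, which is in $L^1\cap L^2$ by Lemma~\ref{lem:gamma}(c).

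It now suffices to prove relative compactness in $L^1$. Let $P$ be the measure on $(T,x,y_1,\dots,y_j)$ obtained from $\nu_L$ and $\mu^{\otimes j}$. Put $k=\lceil\vep N\rceil$, and plant at $y_1$ an independent lattice strand $S''$ of length $k$. In what follows $o(1)$ refers to $L\to\infty$ followed by $\vep\to0$.

On $m\le R$, the marginal of $(T,y_1)$ is at most $R^j\nu_L$. So by \eqref{eq:hit} and the moment bounds, the configurations in which $S''$ meets $T$ have weight $o(1)$. On the others, add $S''$ to $T$ and move $y_1$ to its tip. This map is injective and preserves weights, so its image is dominated by $P$. Since $b_k\ge1-o(1)$, the image differs from $P$ by $o(1)$ in total variation. By \eqref{eq:size} the mean rescaled mass of $S''$ is $O(\vep)$, so $\Psi$ changes by $o(1)$ on average.

By Proposition~\ref{prop:lat}(c), $h^j_L$ is therefore within $o(1)$ in $L^1$ of its convolution with the rescaled $D^{*k}$ in the variable $y_1$. For fixed $\vep$ this kernel converges in $L^1$ to $p_\vep$, by the local central limit theorem. The same holds for each variable, and the Kolmogorov--Riesz criterion applies.
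\end{proof}

\begin{PRP}\label{prop:boltz}
The measures $\nu_L$ converge to a $g$-polymer of total mass one.
\end{PRP}
\begin{proof}
Let $T_1,T_2,T_3$ be the three independent vertex sets above. The measure of the event that a planted one contains $o$ is at most $\sum_{k\ge1}\tau_k*\bar\tau(o)\le C\sigma^{-d}\log N\to0$. So disjointness may be replaced by the event $\Xi=0$, where $\Xi$ is the number of sites other than $o$ lying in at least two of the sets. Fix monomials $\Psi_1,\Psi_2,\Psi_3$, and write $E_L$ for integration against $\Psi_1\Psi_2\Psi_3\,d\nu_L^{\otimes3}$, including the planting steps.

The falling factorial $(\Xi)_r$ is the sum over distinct sites $y_1,\dots,y_r\ne o$ of
\[\prod_{i=1}^r\Big(\sum_{a<b}1\{y_i\in T_a\cap T_b\}-2\cdot1\{y_i\in T_1\cap T_2\cap T_3\}\Big).\]
Expand the product. A term containing only pairs contributes $\gamma^r$ times an integral of three functions $h_L$, in which each variable occurs twice. By Lemma~\ref{lem:L2} it converges to $g^r$ times the corresponding integral in \eqref{eq:mom}. A term containing a triple is dominated by a term containing only pairs. Its integrand tends to zero almost everywhere, since the third occurrence of a variable costs a factor $N^2(\sigma\sqrt N)^{-d}=\gamma/N^2$. By dominated convergence it vanishes in the limit. Therefore
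\[E_L[(\Xi)_r]\to\int\Psi_1\Psi_2\Psi_3\,(g\A)^r\,d\nu^{\otimes3}.\]
These are the factorial moments of a Poisson variable with random mean $g\A$. By Lemma~\ref{lem:mom} they are at most $C^{r+1}(r!)^2$, and hence the ordinary moments $m_r$ satisfy a bound of the same form. Thus $\sum_rm_r^{-1/(2r)}=\infty$. By Carleman's criterion for measures on $[0,\infty)$, the moments determine the distribution. It follows that
\[E_L[1\{\Xi=0\}]\to\int\Psi_1\Psi_2\Psi_3\,e^{-g\A}\,d\nu^{\otimes3}.\]

The measures $1\{\Xi=0\}\nu_L^{\otimes3}$ are tight, and their limit points are dominated by $\nu^{\otimes3}$. So they converge to $e^{-g\A}\nu^{\otimes3}$. Gluing is continuous, and we obtain (ii) for bounded continuous $F$, hence in general. The same proof with two strands, starting from a marked backbone bond, gives (i).

Thus every limit point is a $g$-polymer of mass one. By Theorem~\ref{thm:uniq} there is only one.
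\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:char}}\label{sec:size}

We keep the setting of Proposition~\ref{prop:boltz}, and decrease $\gamma_0$ if necessary. Let $\beta_k(n)$ be the total weight of strands of length $k$ with $n$ vertices, and let $\beta_0=1_{\{0\}}$. Then $\beta_{k+l}\le\beta_k*\beta_l$, with $\ell^1$ error at most $4\vep_l$. By \eqref{eq:size} and Proposition~\ref{prop:lat}(d), $\sum_n(1-e^{-un})\beta_k(n)\le Ck\sqrt u$ for $u\le1$. Hence
\begin{equation}\label{eq:tail}
\sum_{n>Mk^2}\beta_k(n)\le CM^{-1/2}\qquad(M\ge1).
\end{equation}

\begin{LEM}\label{lem:size}
For large $N$ and all $k\ge1$ we have $\|\beta_k\|_\infty\le Ck^{-2}e^{-ck/N}$. Moreover, with $k=\lceil\vep N\rceil$,
\[\lim_{\vep\downarrow0}\ \lim_{\eta\downarrow0}\ \limsup_{L\to\infty}\ \sup_{|j|\le\eta N^2}\|\beta_k(\cdot+j)-\beta_k\|_1=0.\]
\end{LEM}
\begin{proof}
The Borel distribution $e^{-n}n^{n-1}/n!$ is aperiodic, with tail asymptotic to a multiple of $n^{-1/2}$. So its characteristic function is at most $e^{-c\sqrt{|\omega|}}$ in modulus on $[-\pi,\pi]$. Fix $R\ge2$ with $e^{-R},e^{-cR}<1/4$. We claim that, if $\gamma_0$ is small and $N$ is large, then
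\[|\hat\beta_k(\omega)|\le1/4\qquad\text{for }k\le k_*,\quad|\omega|\le\pi,\quad R\le k\sqrt{|\omega|}\le3R.\]
Otherwise there is a sequence of counterexamples with $\gamma\to0$, $N\to\infty$ and $k/N\to x$, along which either $k\to\infty$ or $k$ is constant.

If $k\to\infty$, Proposition~\ref{prop:lat}(a),(d) give $b_k(ze^{-u/k^2})\to\exp(-\sqrt{x^2+2u})$ for $u\ge0$. By the continuity theorem for Laplace transforms, $\hat\beta_k(s/k^2)\to\exp(-\sqrt{x^2-2is})$ locally uniformly. The limit has modulus at most $e^{-\sqrt{|s|}}$, a contradiction. If $k$ is constant, note that $L\to\infty$, so $\beta_1(n)\sim z^nn^{n-1}/n!$ for each $n$. Since $b_1\to1$, \eqref{eq:tail} forces $z\to1/e$. So $\beta_k$ converges in $\ell^1$ to the $k$-th convolution power of the Borel distribution, again a contradiction.

Now use $|\hat\beta_k|\le|\hat\beta_{k'}||\hat\beta_{k''}|+4\vep_k$, with $k',k''$ the two halves of $k$. By induction, for $k\le k_*$ and $k\sqrt{|\omega|}\ge R$,
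\[|\hat\beta_k(\omega)|\le\tfrac14\wedge\big(C(k\sqrt{|\omega|})^{-1}+C\vep_k\big).\]
By Parseval's identity $\|\beta_k\|_2\le\frac14\|\beta_{k'}\|_2+C/k$, so $\|\beta_k\|_2\le C/k$ for $k\le k_*$. The supremum bound follows from $\beta_k\le\beta_j*\beta_j*\beta_{k-2j}$ with $j=k'\wedge k_*$.

Finally let $k=\lceil\vep N\rceil$. As $\eta\downarrow0$, the displayed bound shows that translation by $j$ changes $\beta_{k'}*\beta_{k''}$ by at most $C(\vep_k+o(1))/k$ in $\ell^2$. By \eqref{eq:tail} the change in $\ell^1$ is at most $C\sqrt M(\vep_k+o(1))+CM^{-1/2}$ for every $M$. Since $\|\beta_k-\beta_{k'}*\beta_{k''}\|_1\le4\vep_k$, the result follows.
\end{proof}

\begin{PRP}\label{prop:fixed}
The mass has a positive continuous density under $\nu$. If $n/N^2\to m\in(0,\infty)$, then $\nu_L(\,\cdot\mid|T|=n)$ converges to a probability measure on $\SP_+$ that depends only on $g$ and $m$. These limits form a version of the conditional law of $\nu$ given the mass.
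\end{PRP}
\begin{proof}
Let $Q_n=N^2\nu_L(\,\cdot\,;|T|=n)$, with $n/N^2$ in a compact subset of $(0,\infty)$. We approximate $Q_n$ by detaching a short piece at the tip.

First we discard short backbones. Put $\bar\beta=\sum_{l\ge0}\beta_l$. Marking a vertex, as in \eqref{eq:size}, gives $n\beta_l(n)\le l\,\beta_l*\bar\beta(n)$. Lemma~\ref{lem:size} gives $\|\beta_l\|_3\le Cl^{-4/3}$ and $\|\bar\beta\|_{3/2}\le CN^{1/3}$. By H\"older's inequality, lengths at most $2\zeta N$ contribute at most $C\zeta^{2/3}$ to $Q_n$.

Fix $\zeta$, and let $k=\lceil\vep N\rceil$ with $\vep<\zeta$. Consider pairs consisting of a lattice strand $S'$ longer than $\zeta N$ and a strand $S''$ of length $k$ planted at its tip, with $n$ vertices in total. Give such a pair $N$ times the product of the two weights. Disjoint pairs are exactly the strands counted by $Q_n$ that are longer than $\zeta N+k$.

To bound the intersecting pairs, cut $S'$ into two halves. For each position of the other half, \eqref{eq:hit} bounds the weight of $S''$ meeting a given half. Lemma~\ref{lem:size} bounds the weight of that other half having the required size. So intersecting pairs contribute at most $C\vep_k/\zeta^2$.

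Next, for any $\eta>0$, the strands $S''$ whose rescaled mass, intrinsic diameter or spatial diameter exceeds $\eta$ have total weight tending to $0$ as $L\to\infty$ and then $\vep\to0$. For the mass this is \eqref{eq:size}. For the diameters, attach $S''$ to the tip of an independent $\nu_L$-strand. By \eqref{eq:hit} the two are disjoint except on a set of small weight. By Proposition~\ref{prop:tight}(b),(c), a piece of small mass then has small diameters, again except on a set of small weight. For each $S''$, the strands $S'$ of the required size contribute at most $C/\zeta$ by Lemma~\ref{lem:size}. So pairs with a large $S''$ are negligible too.

Thus $Q_n$ is, up to an arbitrarily small error in total variation, the distribution of $S'$ with a small piece attached. By Lemma~\ref{lem:size} the marginal of $S'$ is at most $C\vep^{-2}\nu_L$. Hence the conclusions of Proposition~\ref{prop:tight} hold for the measures $Q_n$.

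Furthermore, let $\Psi$ be a monomial or the constant $1$. Then $n\mapsto Q_n(\Psi)$ is uniformly approximated by $r*\beta_k$, where $r(n)$ is the integral of $\Psi$ against $Q_n$ over lengths exceeding $\zeta N$. Since $\|r\|_\infty\le C/\zeta$, Lemma~\ref{lem:size} shows that $Q_n(\Psi)$ is bounded and asymptotically equicontinuous as a function of $n/N^2$. By Proposition~\ref{prop:boltz} it therefore converges, locally uniformly on $(0,\infty)$, to a continuous density $q^\Psi$ for the mass under $\Psi\nu$.

It remains to show that the open set $O=\{q^1>0\}$ is $(0,\infty)$. By (ii) and Jensen's inequality, for almost every $m$,
\[mq^1(m)\ge\int_{m_1+m_2+m_3=m}q^1(m_1)q^1(m_2)q^1(m_3)\exp\Big(-g\sum_{i<j}a_{ij}(m_i,m_j)\Big),\]
where $a_{ij}$ is the conditional mean of $A_{ij}$ given the two masses. Each pair $(m_i,m_j)$ parametrizes the plane of integration, and $a_{ij}$ is finite almost everywhere. So the exponential is bounded below outside a set of small area, locally uniformly in $m$. By continuity, $O+O+O\subset O$. Also $O$ accumulates at $0$, because $\nu_\lambda(\SP)$ decays only polynomially. An open set with these two properties is $(0,\infty)$.

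The conditional laws are therefore tight, with limit points carried by $\SP_+$, and each limit point integrates every monomial $\Psi$ to $q^\Psi(m)/q^1(m)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:char}]
Given $g$, fix $\theta>0$ with $g\theta^\alpha\le\gamma_0/2$, and choose $z$ so that $N(z)=\theta\sqrt n$. Then $\gamma\to g\theta^\alpha$. Conditioned on $|T|=n$, the measure $\nu_L$ is the law of $N^{-1}\cdot[\T_{n,L},V]$. So Proposition~\ref{prop:fixed} with $m=\theta^{-2}$ gives the convergence in Theorem~\ref{thm:main}. When $g=0$ we have $\nu=\nu^0$ by Theorem~\ref{thm:uniq}, and the limit is $P_0$.

Proposition~\ref{prop:boltz} gives a $g$-polymer for small $g$, and scaling gives one for every $g$. Uniqueness is Theorem~\ref{thm:uniq}. The last assertion of Theorem~\ref{thm:char} follows from Proposition~\ref{prop:fixed} and Theorem~\ref{thm:main}, since $n/N^2\to m$ implies $\sigma^{-d}n^{\alpha/2}\to gm^{\alpha/2}$.
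\end{proof}

\section{Proof of Theorem~\ref{thm:sing}}\label{sec:sing}

Write $-S$ for $S$ with $\phi$ replaced by $-\phi$. Let $S,S'$ be independent samples from a polymer with a common root, and let $h$ be the density of $\int\bar\mu^{\otimes2}\,d\nu$. The computation in Lemma~\ref{lem:mom}(b) gives
\begin{equation}\label{eq:nondeg}
\int\big(A(S,S')-A(S,-S')\big)^2\,d\nu^{\otimes2}=\iint\big(h(y_1,y_2)-h(y_1,-y_2)\big)^2\,dy_1\,dy_2.
\end{equation}
If the embedding is conditionally Brownian, this is strictly positive. Indeed, by \eqref{eq:sample} two sampled points share an ancestral segment of positive length. So $h$ gives more mass to $\{y_1\cdot y_2>0\}$ than to $\{y_1\cdot y_2<0\}$.

\medskip\noindent{\it Proof of (a).} Suppose that the embedding is conditionally Brownian. Then $\nu(dS)\,ds$ is invariant under reflecting the part of the embedding beyond the backbone point at height $s$. For almost every $s$ this is not a branch point, so $(S,s)$ determines the two strands in Condition~\ref{cond}(i). Hence $e^{-gA_{12}}\nu^{\otimes2}$ is invariant under $S_2\mapsto-S_2$. So is $\nu^{\otimes2}$, and therefore $A_{12}$ is invariant almost everywhere. By construction and uniqueness, $\nu$ is invariant under exchange of root and tip. Applying this to $S_1$ shows that \eqref{eq:nondeg} vanishes, a contradiction.\qed

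\medskip\noindent{\it Proof of (b).} Let $f\nu^0$ be the absolutely continuous part of $\nu$ with respect to $\nu^0$. Then $f(-S)=f(S)$ almost everywhere, and we must show that $f=0$.

Sample $S$ from $\nu^0$ and mark the points of a Poisson process with intensity $\lambda\mu$. The marks, root and tip span a diagram and cut $S$ into strands $S_e$. By \eqref{eq:sample} for $\nu^0$, given the diagram these are independent, each distributed as $t^{-1}\cdot S$ with $t=\sqrt{1+2\lambda}$. Given the number of marks, the diagram is uniform. Under $\nu^0$ the sampled points are leaves and the branch points have degree three, so gluing is almost surely invertible. Taking absolutely continuous parts in \eqref{eq:sample} for $\nu$ therefore gives
\begin{equation}\label{eq:cocycle}
f(S)=e^{-g\A}\prod_ef(S_e)\quad\text{a.s.}
\end{equation}

Reflect each strand that ends at a mark according to an independent fair sign. Call the resulting strand $S^*$, and its total intersection local time $\A^*$. Then $S^*$ has law $\nu^0$. As $\lambda\to\infty$ the marks become dense, so the reflected strands shrink uniformly and $S^*\to S$ in probability. Approximating $f$ in $L^1(\nu^0)$ by continuous functions shows that $f(S^*)\to f(S)$ in probability. By \eqref{eq:cocycle}, $f(S^*)=f(S)e^{-g(\A^*-\A)}$. Hence
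\begin{equation}\label{eq:contra}
\A^*-\A\to0\quad\text{in probability on }\{f(S)>0\}.
\end{equation}

Given $S$ and the marks, $\A^*-\A$ is a polynomial of degree two in the signs. Call two reflected strands $S_e,S_{e'}$ with a common root a \emph{cherry}. The coefficient of the product of their signs is $\frac12(A(S_e,S_{e'})-A(S_e,-S_{e'}))$. Given the diagram, these coefficients are independent over cherries. By scaling and \eqref{eq:nondeg}, each is $t^{-\alpha}$ times a copy of a fixed square integrable variable that is not identically zero. A uniform binary tree with $n$ leaves has $(1/4+o(1))n$ cherries in probability \cite{MS}, and here $n\sim\lambda m$. By the law of large numbers, with probability tending to one the conditional second moment of $\A^*-\A$ is at least
\[c\,m\,\lambda t^{-2\alpha}\ge c'm\,\lambda^{1-\alpha}.\]
For $d=6,7$ we have $\alpha\le1$, so this is at least $c'm$.

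A polynomial $Z$ of degree two in independent signs satisfies Bonami's inequality $EZ^4\le81(EZ^2)^2$. By the Paley--Zygmund inequality, $Z^2\ge\frac12EZ^2$ with probability at least $1/324$. This contradicts \eqref{eq:contra} unless $f=0$ almost everywhere. The statement about $P_g$ follows by conditioning on the mass and using Theorem~\ref{thm:char}.\qed

\end{document}
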